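\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\mub}{\overline{\mu}_{\min}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
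\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The rational quotient of an $F$-split variety]{On the rational quotient of a Frobenius split variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the base of the maximal rationally chain connected fibration of a smooth projective $F$-split variety is not uniruled and has Kodaira dimension zero, in every dimension and every positive characteristic. For the proof, we extend the theorem of de Jong and Starr on sections to fibres that carry a very free curve of arbitrary genus.
\end{abstract}

\maketitle

\section{Introduction}

Campana and Koll\'ar--Miyaoka--Mori attached to every normal projective variety a fibration that contracts its chains of rational curves (see \cite[IV.5]{Kol96}).

\begin{defn}\label{def:MRCC}
Let $X$ be a normal projective variety over an uncountable algebraically closed field. A dominant rational map $X\dashrightarrow Z$ is the \emph{maximal rationally chain connected (MRCC) fibration} of $X$ if it restricts to a proper morphism $\pi\colon X^0\to Z^0$ of dense open subsets such that $\pi_*\sO_{X^0}=\sO_{Z^0}$, the fibres of $\pi$ are rationally chain connected, and a very general fibre contains every rational curve that meets it.
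\end{defn}

For smooth $X$ in characteristic zero, two theorems describe the base. Graber, Harris and Starr \cite{GHS03} proved that $Z$ is not uniruled. Zhang \cite{Zha05} proved that $\kappa(Z)=0$ if $-(K_X+\Delta)$ is nef for some log canonical pair $(X,\Delta)$.

In positive characteristic, $F$-split varieties play the role of log Calabi--Yau varieties, so one expects both conclusions for them. The difficulty is to lift rational curves from $Z$ to $X$. The theorem of de Jong and Starr \cite{dJS03} does this when the fibres are separably rationally connected. That condition is much stronger than rational chain connectedness, and it can fail even for smooth Fano varieties \cite{WW26}.

The two extreme cases are known. Patakfalvi and Zdanowicz \cite{PZ21} showed that a smooth projective $F$-split variety with trivial canonical bundle is not uniruled, so that $Z=X$. Jovinelly, Lehmann and Riedl \cite{JLR26} showed that $Z$ is a point when $X$ is globally $F$-regular, extending earlier work on threefolds \cite{GLP15}. We treat all smooth $F$-split varieties.

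Since $Z$ is not known to have a smooth projective model, we define its plurigenera by valuations. Let $P_m(Z)$ be the space of rational $m$-canonical forms on $Z$ that are regular at every divisorial valuation of $k(Z)$. If $Z$ is smooth and projective, this is $H^0(Z,mK_Z)$.

\begin{theo}\label{thm:A}
Let $X$ be a smooth projective $F$-split variety over an uncountable algebraically closed field $k$ of characteristic $p>0$, and let $X\dashrightarrow Z$ be its MRCC fibration. Then:
\begin{enumerate}
\item $Z$ is not uniruled;
\item $Z$ has Kodaira dimension zero; more precisely, $P_{p-1}(Z)\neq0$ and $\dim P_m(Z)\leq1$ for all $m\geq 1$;
\item the extension $k(X)/k(Z)$ is separable.
\end{enumerate}
\end{theo}

\begin{rem}
Assertion (1) also excludes inseparable unirulings, so it is not a formal consequence of (2). Assertion (3) is a general property of fibrations of $F$-split varieties, included for completeness. The proof uses neither the minimal model program nor resolution of singularities beyond dimension two.
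\end{rem}

\subsection{Sections of families over curves}
A \emph{positive curve} on a variety $V$ over an algebraically closed field is a morphism $\gamma\colon C\to V_{\sm}$ from a smooth projective curve, of any genus, such that $\gamma^*T_V$ is ample. The theorem of de Jong and Starr corresponds to the case $C=\PP^1$ of the next result.

\begin{theo}\label{thm:B}
Let $K$ be the function field of a curve over an algebraically closed field of characteristic $p>0$. Let $V$ be a geometrically integral and geometrically normal projective variety over $K$. If $V_{\overline K}$ has a positive curve, then $V(K)\neq\emptyset$.
\end{theo}

This gives points on varieties that are not known, or fail, to be separably rationally connected.

\begin{theo}\label{thm:C}
Let $K$ be as in Theorem \ref{thm:B}, and let $V$ be a geometrically integral projective variety over $K$.
\begin{enumerate}
\item If $V_{\overline K}$ is globally $F$-regular, then $V$ has a point over $K^{1/p^e}$ for some $e\geq 0$. One can take $e=0$ if no positive tensor power of $\Omega^1$ has a nonzero section on the smooth locus of $V_{\overline K}$.
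\item If $V_{\overline K}$ is smooth, $F$-split and rationally chain connected, then $V$ has a point over $K^{1/p^e}$ for some $e\geq 0$.
\end{enumerate}
\end{theo}

\subsection{Strategy of the proof of Theorem \ref{thm:A}}
We iterate the purely inseparable crepant covers of \cite{JLR26}. For a globally $F$-regular variety this process stops. For an $F$-split variety it need not, and in Section \ref{sec:tower} we show that it eventually becomes the tower of Frobenius base changes of a fibration. The splitting descends to the base of this fibration, and the geometric generic fibre has a positive curve.

The descended splitting corresponds to a rational top-degree form, on a cyclic cover of the base, that is fixed by the Cartier operator. Theorem \ref{thm:B} lets us test this form at any divisorial valuation of the base. A pole would make the $F$-signature unbounded along the tower, so there are no poles. Finally, a uniruling of the base would force a power of the Cartier operator to annihilate the form, which is impossible.

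\section{Preliminaries}

\subsection{Notation and terminology}
The field $k$ is algebraically closed of characteristic $p>0$, and $F$ is the absolute Frobenius. A variety $X$ is \emph{$F$-split} if there is an $\sO_X$-linear map $\sO_X^{1/p}\to\sO_X$ sending $1$ to $1$. An open subset is \emph{big} if its complement has codimension at least two. A \emph{cover} is a finite surjective morphism of normal varieties. A point is not uniruled.

For a cover $Y'\to Y$, an $\sO_Y$-linear map $T\colon\sO_{Y'}\to\sO_Y$ is the same as a section of $\sO_{Y'}(K_{Y'/Y})$. We call $T$ a \emph{generator} if the divisor of this section is zero. When $Y$ is projective, there is at most one generator with $T(1)=1$.

\subsection{Slopes and positive curves}
For a torsion-free sheaf $\sE$ on a polarized normal projective variety, put
\[
\mub(\sE)=\lim_{e\to\infty}p^{-e}\mu_{\min}(F^{e*}\sE).
\]
This number is finite and depends only on the restriction of $\sE$ to a big open set. Pulling back the sheaf and the polarization by a cover multiplies it by the degree of the cover. On a curve, $\sE$ is ample if and only if $\mub(\sE)>0$ \cite{Bar71}.

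We use the following case of Langer's restriction theorem for strong semistability \cite{Lan10}: a semistable torsion-free sheaf on $\PP^n$, $n\geq2$, is strongly semistable on the geometric generic hypersurface of any sufficiently large degree. The next lemma should be compared with the construction of very free curves recalled in \cite[\S1.4]{JLR26}.

\begin{lem}\label{lem:curve}
Let $(Y,H)$ be a polarized normal projective variety of dimension $n\geq1$. Let $\sE$ be a vector bundle on a big open set $U\subset Y_{\sm}$ with $\mub(\sE)>0$. Then there is a dominant family of morphisms from smooth projective curves to $U$ under which $\sE$ pulls back to an ample bundle. If $n=2$, their images can be taken to be ample divisors.
\end{lem}

\begin{proof}
Ampleness is an open condition. By spreading out, it suffices to find one such curve $C$ over an algebraically closed extension of $k$ with $C\to Y$ dominant. We use induction on $n$, the case $n=1$ being clear.

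Replacing $H$ by a multiple, choose a separable cover $\rho\colon Y\to\PP^n$ with $\rho^*\sO(1)=H$. We may assume that $U=\rho^{-1}(\rho(U))$. Let $\tau\colon\widetilde Y\to\PP^n$ be the Galois closure, and let $g_i\colon\widetilde Y\to Y$ be the morphisms over $\PP^n$. There is an effective divisor $R$ on $\widetilde Y$ such that
\[
\bigoplus_i (g_i^*\sG)(-R)\subset\tau^*\rho_*\sG\subset\bigoplus_i g_i^*\sG
\]
for every vector bundle $\sG$ on $U$. Indeed, this can be checked locally on $\rho(U)$, where $\sG$ is trivial. The three sheaves have the same rank, so $\mub(\rho_*\sG)\geq a\,\mub(\sG)-b$, with $a>0$ and $b$ independent of $\sG$. Hence $\mathcal W=\rho_*F^{e*}\sE$ has $\mu_{\min}(\mathcal W)>0$ for large $e$.

Apply Langer's theorem to the Harder--Narasimhan factors of $\mathcal W$. We get $\mub(\mathcal W|_D)>0$ for the geometric generic hypersurface $D$ of large degree. By Bertini's theorem $\rho^{-1}(D)$ is irreducible; let $Y'$ be the normalization of its reduction. On a big open subset of $Y'$, the pullback of $F^{e*}\sE$ is a quotient of the pullback of $\mathcal W|_D$. Thus $\mub(\sE|_{Y'})>0$, and the induction hypothesis applies to $Y'$.
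\end{proof}

The following is the usual rigidity argument of Campana and Koll\'ar--Miyaoka--Mori.

\begin{lem}\label{lem:RCC}
Let $V$ be a normal projective variety with a positive curve. Then positive curves cover a dense open subset of $V$, and $V$ is rationally chain connected.
\end{lem}

\begin{proof}
Let $\gamma\colon C\to V_{\sm}$ be positive, and fix distinct points $c_1,c_2\in C$. After precomposing with a power of Frobenius, $H^1(C,\gamma^*T_V(-c_1-c_2))=0$. So evaluation at $(c_1,c_2)$ is smooth at $[\gamma]$, which gives the first claim.

For the second, we may assume $k$ uncountable. Let $\pi\colon V\dashrightarrow Z$ be the MRCC fibration, with $Z$ projective, and suppose that $\dim Z>0$. For a very general $x\in V$, there is a one-parameter family $\gamma_t$ with $\gamma_t(c_1)=x$ and with $\pi(\gamma_t(c_2))$ nonconstant. It gives a rational map $g\colon C\times B\dashrightarrow V$, where $B$ is a smooth projective curve.

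Resolve $g$ by blowing up points. An exceptional fibre over a point of $\{c_1\}\times B$ maps to a chain of rational curves through $x$, hence into the fibre of $\pi$ through $x$. Therefore $\pi\circ g$ is a morphism near $\{c_1\}\times B$ and contracts this curve. By the rigidity lemma $\pi\circ\gamma_t$ is independent of $t$, a contradiction.
\end{proof}

\subsection{Crepant covers}
Let $\sF\subset T_Y$ be a $p$-closed foliation on a normal projective variety. The \emph{associated cover} $g\colon Y'\to Y$ is the normalization in $(k(Y)^{\sF})^{1/p}$. Let $\sK\subset T_{Y'}$ be the foliation of derivations over $k(Y)$. By \cite{Eke87} (see also \cite[\S2.5]{JLR26}), in codimension one we have an exact sequence and relations
\begin{equation}\label{eq:Ekedahl}
\begin{gathered}
0\to\sK\to T_{Y'}\to g^*\sF\to0,\qquad F^*\sK\cong g^*(T_Y/\sF),\\
pK_{Y'/Y}\sim(p-1)\,g^*c_1(T_Y/\sF).
\end{gathered}
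\end{equation}
Moreover, at points of codimension one, $\sO_Y$ has a $p$-basis over $\sO_Y^{\sF}$, and the module of relative differentials is $\sF^\vee$.

\begin{thm}[{\cite[Theorem 1.7, Corollaries 3.4 and 3.5]{JLR26}}]\label{thm:JLR}
Let $Y$ be a polarized normal projective $F$-split variety. Semistable sheaves on $Y$ are strongly semistable, and every quotient of $T_Y$ has pseudo-effective first Chern class. The part $T_Y^+\subset T_Y$ of the Harder--Narasimhan filtration with positive slopes is a $p$-closed foliation.
\end{thm}

In particular, $T_Y/T_Y^+$ is zero or strongly semistable of slope zero. The next observation is also used in \cite{JLR26}; we include its proof.

\begin{lem}\label{lem:crepant}
In this situation, let $Y'\to Y$ be the cover associated with $T_Y^+$. Every splitting $\varphi$ of $Y$ restricts to a generator $T\colon\sO_{Y'}\to\sO_Y$, and $Y'$ is $F$-split.
\end{lem}

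\begin{proof}
The divisor of $T$ is effective and has degree zero by \eqref{eq:Ekedahl}, so it is zero. By duality, the restriction of $\varphi\circ\varphi^{1/p}$ to $\sO_{Y'}^{1/p}$ equals $T\circ\varphi'$ for an $\sO_{Y'}$-linear map $\varphi'\colon\sO_{Y'}^{1/p}\to\sO_{Y'}$. For every local section $a$ of $\sO_{Y'}$ we get $T(a\varphi'(1))=T(a)$. Hence $\varphi'(1)=1$.
\end{proof}

\subsection{The Cartier operator and the $F$-signature}
Let $z_1,\dots,z_r$ be $p$-independent elements of a function field $L$ over $k$. Put $M=L^p(z_1,\dots,z_r)$ and $dz=dz_1\wedge\dots\wedge dz_r$. Let $\Phi_z\colon M^{1/p}\to L$ be the $L$-linear map that extracts the coefficient of $(z_1\cdots z_r)^{(p-1)/p}$ in the monomial basis. The Cartier operator $\mathsf C$ satisfies
\begin{equation}\label{eq:Cartier}
\mathsf C(g\,dz)=\Phi_z(g^{1/p})\,dz\qquad(g\in M).
\end{equation}
On forms of top degree, $\mathsf C$ is the Grothendieck trace of Frobenius.

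The $F$-signature $s(R)$ of an $F$-finite local domain lies in $[0,1]$, and it is positive exactly when $R$ is strongly $F$-regular \cite{AL03,Tuc12}. We need the transformation rule of Carvajal-Rojas.

\begin{thm}[{\cite[\S4]{CR22}}]\label{thm:CR}
Let $(R,\m)\subset(S,\n)$ be a finite local extension of $F$-finite normal local domains, of generic degree $d$. Suppose that $T$ generates the $S$-module $\Hom_R(S,R)$, that $T$ is surjective, and that $T(\n)\subset\m$. Then
\[
[S/\n:R/\m]\cdot s(S)=d\cdot s(R).
\]
\end{thm}

\section{Sections of families with positive curves}\label{sec:sections}

In the first two lemmas, $\sV$ is a projective variety, $\pi\colon\sV\to\PP^1$ is a surjective morphism of positive relative dimension, and $W\subset\sV$ is the smooth locus of $\pi$. A curve is \emph{horizontal} if it dominates $\PP^1$.

\begin{lem}\label{lem:horizontal}
Suppose that the geometric generic fibre of $\pi$ is integral and normal and has a positive curve. If $\pi(W)=\PP^1$, then there is a horizontal morphism $\gamma\colon C\to W$ from a smooth projective curve such that $\gamma^*T_{W/\PP^1}$ is ample.
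\end{lem}

\begin{proof}
\emph{Step 1: reduction to $\Fbar$.}
Spread out $\pi$ and the positive curve over a smooth variety $S$ over $\Fbar$ whose function field lies in $k$. The hypotheses hold over a general closed point $s\in S$. Suppose that $\gamma\colon C\to W_s$ has been found. Then $\gamma^*T_{W_s}$ is ample, so its $H^1$ vanishes after precomposing with a power of Frobenius. Thus $\Mor_S(C\times S,W_S)\to S$ is smooth at $[\gamma]$. The required properties are open, so we obtain a curve over $k$.

We may therefore assume $k=\Fbar$. Over this field, any negative definite configuration of curves on a smooth projective surface can be contracted, and the result is a normal projective surface \cite[Theorem 2.9]{Art62}.

\emph{Step 2: a complete horizontal curve in $W$.}
This step is in the spirit of Moret-Bailly's construction of integral points \cite{MB89}. By Lemma \ref{lem:RCC}, there is a dense open set $W^+\subset W$ whose geometric generic fibre is covered by positive curves. Choose a finite set $\Sigma\subset\PP^1$ outside which the fibres are integral and normal, and a point $w_b\in W$ over each $b\in\Sigma$.

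Let $R\subset\sV$ be a general complete intersection surface of large degree through the points $w_b$; if $\dim\sV=2$, let $R=\sV$. By Bertini's theorem, $R$ is irreducible, meets $W^+$, and has geometrically integral generic fibre over $\PP^1$. Over $\PP^1\setminus\Sigma$, the set $\sV\setminus W$ has codimension at least two, so it meets $R$ in finitely many points. Hence every fibre of $R\to\PP^1$ meets $W$.

On a resolution of $R$, consider the curves disjoint from the preimage of $W$. They are vertical, and their union contains no whole fibre. They are therefore negative definite, and we contract them. A big open subset of the resulting projective surface maps to $W$. A general very ample curve on it gives a complete horizontal curve $C_0\to W$ that meets $W^+$.

\emph{Step 3: positivity.}
Replace $C_0$ by a finite cover so that a positive curve through its generic point is defined over $k(C_0)$, together with a rational point mapping to that point. We obtain a smooth projective surface $R'\to C_0$ with connected fibres, a section $\sigma$, and a morphism $R'\to\sV$ over $\PP^1$. Both $\sigma$ and the generic fibre map into $W$, and $T_{W/\PP^1}$ is ample on the generic fibre.

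Contract the components of fibres that are disjoint from $\sigma$. This gives a normal projective surface $R''\to C_0$, a big open subset of which maps to $W$. Let $\sE$ be the pullback of $T_{W/\PP^1}$, let $H$ be ample on $R''$, and let $D$ be a fibre. If $\sE_\eta$ is the restriction to the generic fibre, then
\[
\mub^{\,H+tD}(\sE)\geq\mub^{\,H}(\sE)+t\,\mub(\sE_\eta)>0\qquad(t\gg0).
\]
Lemma \ref{lem:curve} gives the required curve. It is horizontal because its image in $R''$ is ample.
\end{proof}

\begin{lem}\label{lem:section}
If there is a horizontal curve $\gamma\colon C\to W$ with $\gamma^*T_{W/\PP^1}$ ample, then $\pi$ has a section.
\end{lem}

\begin{proof}
After precomposing with Frobenius, we may assume that $H^1(C,\gamma^*T_{W/\PP^1})=0$ and that $A=(\pi\gamma)^*\sO(1)$ is very ample. Then $\Mor(C,W)\to\Mor(C,\PP^1)$ is smooth at $[\gamma]$. Consequently, the map $C\to\PP^1$ given by any pair in a dense open subset of $H^0(C,A)^{\oplus2}$ lifts to $W$.

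Choose $a_0\in H^0(C,A)$ with a simple zero $c$, and choose general $a,b\in H^0(C,A)$. The line $\epsilon\mapsto(a_0+\epsilon a,\epsilon b)$ meets this open subset. So over a finite extension of $k(\epsilon)$, the map
\[
t=\frac{a_0+\epsilon a}{\epsilon b}=\frac z\epsilon+\frac ab,\qquad z=\frac{a_0}{b},
\]
lifts to $W$. Completing at a place over $\epsilon=0$, we get a lift $\gamma'\colon C_{k((\tau))}\to W$ with $0\neq\epsilon\in\tau k[[\tau]]$.

The function $z$ is a uniformizer at $c$. Let $x$ be a variable. The substitution $z\mapsto\epsilon x$ defines a point $\xi\in C(k(x)[[\tau]])$ that reduces to $c$. By properness, $\gamma'(\xi)\in\sV(k(x)((\tau)))$ specializes to a $k(x)$-point of $\sV$. This point lies over $t=x+(a/b)(c)$, so it defines a section.
\end{proof}

\begin{prop}\label{prop:localglobal}
Theorem \ref{thm:B} holds if $V_{\sm}$ has a point over the completion of $K$ at every closed point of the curve.
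\end{prop}

\begin{proof}
We may assume $\dim V>0$. Write $K$ as a finite separable extension of $k(t)$ and replace $V$ by its Weil restriction, as in \cite{GHS03}. Geometrically, this is a product of conjugates of $V$. It has a positive curve: take a curve dominating a positive curve in each factor. The other hypotheses are also preserved, so we may assume $K=k(t)$.

Take a projective model $\sV\to\PP^1$ of $V$. All but finitely many fibres meet the smooth locus. At each of the others we have a formal section whose generic point lies in $V_{\sm}$. By N\'eron desingularization \cite[\S4]{Art69}, finitely many blow-ups at closed points move it into the smooth locus. Now apply Lemmas \ref{lem:horizontal} and \ref{lem:section}.
\end{proof}

To remove the local hypothesis, we deform a cover of the base while fixing it formally at the bad places. This idea is due to de Jong and Starr \cite{dJS03}.

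\begin{proof}[Proof of Theorem \ref{thm:B}]
Write $K=k(B)$. Fix a model of $V$ and a finite set $\Sigma\subset B$ outside which every fibre meets the smooth locus. Choose a finite separable extension $E/K$ with $V_{\sm}(E)\neq\emptyset$; we may assume $E\neq K$. Write $E=K[y]/(P)$, with $P$ monic and with coefficients regular at $\Sigma$. Let $u\in K^\times$ vanish to high order at $\Sigma$.

Let $\Omega$ be an algebraic closure of $k((\tau))$. Then $\mathbb K=K((\tau))\otimes_{k((\tau))}\Omega$ is a field containing $\Omega(B)$. It is the union of the fields $K((\sigma))$, where $k((\sigma))$ runs through the finite extensions of $k((\tau))$. By Hensel's lemma, the monic polynomial
\[
P(y)+\tau^{-1}uy
\]
has a root $y_0\in\tau K[[\tau]]$. Put $K'=\Omega(B)(y_0)\subset\mathbb K$. This is the function field of a curve over $\Omega$.

By Krasner's lemma, the completion of $K'$ at any place over $\Sigma$ contains a root of $P$. So $V_{\sm}$ has a point there. At all other places it has a point by Hensel's lemma. Proposition \ref{prop:localglobal}, applied over $\Omega$, gives $V(K')\neq\emptyset$. Hence $V$ has a point over some $K((\sigma))$, and by properness it has one over $K$.
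\end{proof}

\section{The iterated crepant covers}\label{sec:tower}

In this section $X$ is a normal projective $F$-split variety of dimension $n\geq1$, with a very ample divisor $H$. On a cover $Y\to X$ we put $\deg D=(D\cdot H^{n-1})/\deg(Y/X)$. Degrees and $\mub$ are then invariant under pullback.

\subsection{Stabilization}
Put $X_0=X$, and let $g_m\colon X_{m+1}\to X_m$ be the cover associated with $T^+_{X_m}$. By Lemma \ref{lem:crepant}, every $X_m$ is $F$-split, and $\deg T^+_{X_m}=\deg T_{X_m}$ is independent of $m$.

\begin{lem}\label{lem:stable}
For $m\gg0$, the map $T^+_{X_{m+1}}\to g_m^*T^+_{X_m}$ given by \eqref{eq:Ekedahl} is an isomorphism in codimension one.
\end{lem}

\begin{proof}
Its kernel lies in $\sK$, which is zero or semistable of slope zero. So its image has degree at least $\deg T^+_{X_{m+1}}=\deg g_m^*T^+_{X_m}$. All Harder--Narasimhan slopes of the target are positive, so the map is surjective in codimension one. The ranks of the $T^+_{X_m}$ are therefore nondecreasing, and they stabilize.
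\end{proof}

Fix $m_0$ such that the lemma holds for all $m\geq m_0$. Set
\[
Y_e=X_{m_0+e},\qquad L_e=k(Y_e),\qquad\sF_e=T^+_{Y_e},
\]
and write $Y$, $L$, $\sF$ when $e=0$. Let $d$ be the rank of $\sF$ and put $r=n-d$, so that $[L_{e+1}:L_e]=p^r$. Let $T_e\colon\sO_{Y_{e+1}}\to\sO_{Y_e}$ be the generator with $T_e(1)=1$. We identify the underlying spaces of all the $Y_e$.

\begin{lem}\label{lem:basechange}
At every point of codimension at most one,
\begin{equation}\label{eq:basechange}
\sO_{Y_{e+1}}=\sO_{Y_{e+2}}^{\,p}\otimes_{\sO_{Y_{e+1}}^{\,p}}\sO_{Y_e}.
\end{equation}
\end{lem}

\begin{proof}
Let $S$ be the local ring of $Y_{e+1}$. The local rings $S'$ of $\sO_{Y_{e+2}}^p$ and $S''$ of $\sO_{Y_e}$ are the rings of constants of $\sF_{e+1}$ and of $\sK$. By Lemma \ref{lem:stable}, $T_{Y_{e+1}}=\sF_{e+1}\oplus\sK$ at this point. So $dS'$ and $dS''$ generate $\Omega_S$. Thus $S$ is finite, radicial and unramified over the subring $S'S''$, and hence equals it. The multiplication map in \eqref{eq:basechange} is then a surjection of free $S''$-modules of rank $p^r$.
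\end{proof}

\subsection{Algebraicity}
The fields $M_e=L_e^{p^e}$ form a decreasing sequence in $L$, with $L^{p^e}\subset M_e$ and $[L:M_e]=p^{de}$. Put
\[
K=\bigcap_{e\geq0}M_e.
\]
The count of sections in the next proof follows the algebraicity criteria of Bogomolov--McQuillan \cite{BM16} and Bost \cite{Bos01}.

\begin{prop}\label{prop:algebraic}
The extension $L/K$ is regular of transcendence degree $d$, and $L_e=L\otimes_KK^{1/p^e}$ for all $e$.
\end{prop}

\begin{proof}
The case $d=0$ is clear, so assume $d>0$. Let $R$ be the local ring of $Y$ at a point of codimension at most one, and put $R_e=R\cap M_e$. Raising \eqref{eq:basechange} to the power $p^{e+1}$ gives $R_{e+1}=R_{e+2}R_e^p$. Hence $R_1=R_eR^p$, and
\begin{equation}\label{eq:omega}
\Omega_{R/R_e}=\Omega_{R/R_1}=\sF^\vee\otimes R\qquad(e\geq1).
\end{equation}
In particular, a $p$-basis $x_1,\dots,x_d$ of $L/M_1$ generates $L$ over every $M_e$. With $t_i=1\otimes x_i-x_i\otimes1$, comparing degrees gives
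\[
L\otimes_{M_e}L=L[t_1,\dots,t_d]/(t_1^{p^e},\dots,t_d^{p^e}).
\]
In the limit, $b\mapsto1\otimes b$ defines an embedding $\iota\colon L\to L[[t]]=L[[t_1,\dots,t_d]]$.

\emph{Step 1: the induced map $L\otimes_KL\to L[[t]]$ is injective.}
Take $b_1,\dots,b_l\in L$. The space of $L$-linear relations among the $1\otimes b_i$ in $L\otimes_{M_e}L$ is defined over $M_e$. These spaces decrease with $e$, and for large $e$ they equal the space of relations among the $\iota(b_i)$. The reduced echelon basis of the latter therefore has entries in every $M_e$, hence in $K$. This proves injectivity.

For every finite extension $L'/L$, the ring $L'\otimes_KL$ then embeds in the domain $L'[[t]]$. So $L/K$ is regular.

\emph{Step 2: the transcendence degree.}
Let $\Gamma\subset Y\times Y$ be the closure of the image of $\Spec L[[t]]$. By Step 1, $\dim\Gamma=n+\operatorname{trdeg}(L/K)$. This is at least $n+d$, since the $t_i$ are algebraically independent over $L$.

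Let $V_N$ be the image of $H^0(Y\times Y,\sO(NH)\boxtimes\sO(NH))$ on $\Gamma$, filtered by the order of vanishing in $L[[t]]$. An element of order $j$ has a leading term, which is a rational section of $(\Sym^j\sF^\vee)(2NH)$. We claim that it is regular in codimension one.

Take $R$ as above and $p^e>j$, and let $I$ be the kernel of $R\otimes_{R_e}R\to R$. By \eqref{eq:omega}, there are surjections $\Sym^i\sF^\vee\otimes R\to I^i/I^{i+1}$. For $i\leq j$ they are generically injective, hence bijective. Thus $(R\otimes_{R_e}R)/I^j$ is torsion-free. Our element therefore lies in $I^j$, which proves the claim.

Let $U\subset Y_{\sm}$ be a big open set on which $\sF$ is locally free. We have shown that
\[
\dim V_N\leq\sum_{j\geq0}h^0\bigl(U,(\Sym^j\sF^\vee)(2NH)\bigr).
\]
By Theorem \ref{thm:JLR} and Lemma \ref{lem:curve}, $\sF$ is ample on a dominant family of complete curves in $U$. On the geometric generic member, some Frobenius pullback of $\sF^\vee$ is a subbundle of a sum of negative line bundles. Hence there is a constant $c$ such that the terms with $j>cN$ vanish.

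An embedding $\sF^\vee\subset\sO(aH)^{\oplus d}$ bounds each remaining term by $O(N^{d-1+n})$. So $\dim V_N=O(N^{d+n})$, and $\dim\Gamma=n+d$.

Finally, $[L:KL^{p^e}]=p^{de}$ because $L/K$ is separable of transcendence degree $d$. Thus $M_e=KL^{p^e}$, which gives the last assertion.
\end{proof}

\begin{lem}\label{lem:descent}
We have $T_0(K^{1/p})\subset K$. If $\varphi\colon K^{1/p}\to K$ is the restriction of $T_0$, then $T_e=\mathrm{id}_L\otimes\varphi^{1/p^e}$ for all $e$.
\end{lem}

\begin{proof}
By \eqref{eq:basechange}, the map $b^p\mapsto T_{e+1}(b)^p$ extends $\sO_{Y_e}$-linearly to a generator $\sO_{Y_{e+1}}\to\sO_{Y_e}$ sending $1$ to $1$. By uniqueness this is $T_e$. By induction,
\[
T_0(b^{p^e})=T_e(b)^{p^e}\in M_e\qquad(b\in L_{e+1}).
\]
Taking $b\in K^{1/p^{e+1}}$ proves both assertions.
\end{proof}

\subsection{The generic fibre}
Put $K_e=K^{1/p^e}$, $K_\infty=\bigcup K_e$ and $L_\infty=\bigcup L_e$. For $0\leq e\leq\infty$, let $G_e$ be the normalization in $L_e$ of the closure of the point $\Spec L_e\to Y\times\Spec K_e$. It is projective over $K_e$, and for finite $e$ it maps to $Y_e$. For all large $e$, the variety $G_e$ is geometrically normal and $G_\infty=G_e\otimes K_\infty$. We write $G=G_\infty$.

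\begin{lem}\label{lem:psi}
There is an $L_\infty$-linear map $\psi\colon L_\infty^{1/p}\to L_\infty$ with $\psi(1)=1$ that preserves integrality over $\sO_Y$ and defines a splitting of $G$.
\end{lem}

\begin{proof}
A splitting of $Y_1$ restricts to an $\sO_{Y_1}$-linear retraction $\psi_0\colon\sO_Y^{1/p}\to\sO_{Y_1}$. Taking $p$-th roots in \eqref{eq:basechange}, we extend it by base change to compatible retractions $\psi_e\colon\sO_{Y_e}^{1/p}\to\sO_{Y_{e+1}}$. These are defined in codimension one, hence everywhere by normality. Let $\psi$ be their union.

Let $\Spec A\subset Y$ be open, and let $A_\infty$ be the integral closure of $A$ in $L_\infty$. The ring $B=K_\infty[A_\infty]$ is finite and birational over $K_\infty[A]$. Its normalization $B^\nu$ is an affine chart of $G$, and $\psi(B^{1/p})\subset B$.

The conductor $\mathfrak c$ of $B\subset B^\nu$ satisfies $\psi(\mathfrak c^{1/p})\subset\mathfrak c$, because the left side is an ideal of $B^\nu$ contained in $B$. For $b\in B^\nu$ we get $\psi(b^{1/p})\mathfrak c\subset\mathfrak c$. Hence $\psi(b^{1/p})\in B^\nu$.
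\end{proof}

\begin{prop}\label{prop:fibre}
If $d>0$, then $G_{\overline K}$ has a positive curve.
\end{prop}

\begin{proof}
Since $K_\infty$ is perfect, $G_{\overline K}$ is normal and $F$-split. By Theorem \ref{thm:JLR} and Lemma \ref{lem:curve}, it suffices to show that its tangent sheaf equals its positive part for the polarization $H$.

Suppose not. The positive part is Galois invariant, so the associated cover descends to a nontrivial cover $G'\to G$. Its function field is $L_\infty(a_1^{1/p},\dots,a_l^{1/p})$, where $l\geq1$ and the $a_i$ are $p$-independent in $L_\infty$. By Lemma \ref{lem:crepant}, $\psi$ restricts to a generator $\sO_{G'}\to\sO_G$.

For large $e$, let $Y_e'\to Y_e$ be the normalization in $L_e(a_1^{1/p},\dots,a_l^{1/p})$. The map $\psi$ restricts to $T'_e\colon\sO_{Y'_e}\to\sO_{Y_e}$. Let $D_e\sim K_{Y'_e/Y_e}$ be its divisor. We estimate $\deg D_e$ in two ways.

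First, $Y'_e$ is associated with the foliation $\mathcal H_e=\bigcap\ker(da_i)$. Proposition \ref{prop:algebraic} shows that $\sF_e$ consists of the derivations over $K_e$. The $da_i$ are linearly independent in $\Omega_{L_\infty}=\Omega_{L_e/K_e}\otimes L_\infty$. So $\sF_e\to T_{Y_e}/\mathcal H_e$ is generically surjective, and \eqref{eq:Ekedahl} gives
\begin{equation}\label{eq:lower}
\deg D_e\geq\frac{p-1}{p}\,l\,\mub(\sF)>0.
\end{equation}

Second, fix a large $e_0$ such that $G$, $G'$ and the generator descend to $K_{e_0}$. Let $B$ be a smooth variety with function field $K_{e_0}$. Let $U\subset Y_{e_0}$ be the open set over which $Y_{e_0}\dashrightarrow B$ and $Y'_{e_0}\dashrightarrow B$ are smooth morphisms and $T'_{e_0}$ has no zero. Since $G$ and $G'$ are geometrically normal, $U$ contains every point of codimension one whose valuation is trivial on $K$.

Over $U$, the varieties $Y_e$ and $Y'_e$ and the map $T'_e$ are obtained by Frobenius base change on $B$. So $D_e$ is supported over the divisorial part $\Delta$ of $Y_{e_0}\setminus U$. Let $\Delta_e\subset Y_e$ be the reduced preimage of $\Delta$. Since $T'_e(1)=1$, the map $T'_e$ is not divisible by a uniformizer of any prime divisor of $Y_e$. Hence $D_e$ is at most the pullback of $\Delta_e$.

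For each component of $\Delta$, some $u\in K^\times$ has positive valuation along it. As $u^{1/p^e}\in L_e$, the ramification index of $Y_e\to Y_{e_0}$ along this component tends to infinity. Therefore $\deg D_e\leq\deg\Delta_e\to0$, contradicting \eqref{eq:lower}.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:C}}

We keep the notation of Section \ref{sec:tower} and now assume that $X$ is smooth. Until the proof of Theorem \ref{thm:A}, we also assume $r>0$.

Choose a $p$-basis $z_1,\dots,z_r$ of $K$. There is $f\in K^\times$ such that the map of Lemma \ref{lem:descent} is $\varphi=\Phi_z(f^{1/p}\cdot{})$. Put
\[
K'=K(c),\qquad c^{p-1}=f^{-1},\qquad\omega=c\,dz.
\]
Since $c=c^pf$, formula \eqref{eq:Cartier} gives
\begin{equation}\label{eq:fixed}
\mathsf C(g\omega)=\varphi(g^{1/p})\,\omega,\qquad\text{in particular}\qquad\mathsf C(\omega)=\omega.
\end{equation}
This holds for $g$ in any separable algebraic extension of $K'$, with $\varphi$ extended by base change.

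\begin{lem}\label{lem:divisible}
The divisor of $f$ on $Y$ is divisible by $p-1$.
\end{lem}

\begin{proof}
At a point of codimension one, choose a $p$-basis $a_1^{1/p},\dots,a_r^{1/p}$ of $\sO_{Y_1}$ over $\sO_Y$. Then $M_1=L^p(z)=L^p(a)$, so $dz=J\,da$ with $J\in M_1^\times$. For $g\in M_1$, formula \eqref{eq:Cartier} gives
\[
T_0(g^{1/p})\,dz=\mathsf C(gf\,dz)=\Phi_a\bigl((gfJ)^{1/p}\bigr)\,da.
\]
Thus $T_0=\Phi_a((fJ^{1-p})^{1/p}\cdot{})$. Both $T_0$ and $\Phi_a$ are generators at the chosen point, so $fJ^{1-p}$ is a unit there.
\end{proof}

\begin{prop}\label{prop:regular}
At every divisorial valuation $v$ of $K$, the integer $v(f)$ is divisible by $p-1$, and $\omega$ is regular at every extension of $v$ to $K'$.
\end{prop}

\begin{proof}
Let $E$ be the fraction field of the strict henselization of $\sO_v$. Put $E_e=E^{1/p^e}=E\otimes_KK_e$ and $E_\infty=\bigcup E_e$.

\emph{Step 1: a point of the generic fibre.}
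Lift a transcendence basis of the residue field of $v$ to $u_1,\dots,u_{r-1}\in\sO_v$. The field $E$ contains a separable closure of $k(u_1,\dots,u_{r-1})$, so $E_\infty$ contains an algebraic closure $k'$ of it. The compositum $k'K_e\subset E_\infty$ is the function field of a curve over $k'$. By Proposition \ref{prop:fibre} and Theorem \ref{thm:B}, there is a point $x\in G(E_\infty)$. (If $d=0$, this is trivial.)

For all large $e$, this is a point of $G_e(E_e)$. By properness it gives compatible morphisms
\[
\Spec\sO_{E_e}\longrightarrow Y_e.
\]
Let $(S_e,\n_e)$ be the local ring of $Y_e$ at the image of the closed point.

\emph{Step 2: divisibility.}
Put $q=p^{m_0}$, so that $f^q\in k(X)$. The ramification indices of $Y\to X$ are powers of $p$. By Lemma \ref{lem:divisible}, the divisor of $f^q$ on $X$ is divisible by $p-1$. Since $X$ is smooth, the Kummer class of $f^q$ extends to a $\mu_{p-1}$-torsor on $X$.

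Its pullback to $G$ is the constant torsor defined by $f^q\in K_\infty$, because this holds generically and $G$ is normal. Its pullback to the strictly henselian ring $\sO_{E_\infty}$ is trivial. So $f^q$ is a $(p-1)$-st power in $E_\infty$, and $p-1$ divides $v(f)$. In particular, every extension of $v$ to $K'$ is induced by an embedding $K'\subset E$. Fix one.

\emph{Step 3: absence of poles.}
The Cartier operator strictly lowers any pole order greater than one. By \eqref{eq:fixed}, $\omega$ has at most a simple pole. Suppose that it has one.

For $g\in\m_E$, the form $g\omega$ is regular, and hence so is $\mathsf C(g\omega)$. By \eqref{eq:fixed}, $\varphi(\m_E^{1/p})\subset\m_E$. For large $e$ we have
\[
S_{e+1}\subset\sO_{G_{e+1},x}=\sO_{G_e,x}\otimes_{K_e}K_{e+1}.
\]
By Lemma \ref{lem:descent}, evaluation at $x$ carries $T_e$ to $\varphi^{1/p^e}\colon E_{e+1}\to E_e$. It follows that $T_e(\n_{e+1})\subset\n_e$.

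The residue field of $S_{e+1}$ embeds in that of $\sO_{E_{e+1}}$, so it has transcendence degree at most $r-1$ over $k$. Its $p$-th powers lie in the residue field of $S_e$. The residue degree is therefore at most $p^{r-1}$, whereas $[L_{e+1}:L_e]=p^r$. Theorem \ref{thm:CR} gives
\[
s(S_{e+1})\geq p\cdot s(S_e)\qquad(e\gg0).
\]
On the other hand, $Y_e$ is $F$-split, so $\sO_{Y_e}$ is a direct summand of $\sO_X^{1/p^{m_0+e}}$. Thus $S_e$ is a direct summand of a regular ring, and it is strongly $F$-regular \cite{HH89}. Hence $0<s(S_e)\leq1$ for all $e$, a contradiction.
\end{proof}

For smooth projective varieties with trivial canonical bundle, the conclusion of the next proposition is the theorem of \cite{PZ21}. Here no such model of $K$ is available, and we argue with function fields.

\begin{prop}\label{prop:nonuniruled}
A variety with function field $K$ is not uniruled.
\end{prop}

\begin{proof}
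Suppose that $K$ has a finite extension $N=N_0(t)$, with $N_0$ a function field over $k$ and $t$ transcendental over $N_0$. By Proposition \ref{prop:regular}, the divisor of $f$ on $\PP^1_{N_0}$ is divisible by $p-1$. After a finite extension of $N_0$, we may therefore assume $K'\subset N$.

Let $N_s$ be the separable closure of $K'$ in $N$. The pullback of $\omega$ to $N_s$ is nonzero, fixed by $\mathsf C$, and regular at every divisorial valuation. Choose $q=p^e$ with $N^q\subset N_s$. After identifying $N_s$ with $N_s^q$, the iterated Cartier operator factors through Grothendieck traces as
\[
\mathsf C^e=\Tr_{N^q/N_s^q}\circ\Tr_{N_s/N^q}.
\]
The trace of a cover preserves regularity in codimension one. So $\Tr_{N_s/N^q}(\omega)$ is a top-degree form on $N_0^q(t^q)$ that is regular at every divisorial valuation. It vanishes, because the projective line has no regular one-form. Thus $\omega=\mathsf C^e(\omega)=0$, a contradiction.
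\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume $\dim X>0$. Let $Z$ be a normal projective variety with function field $K_*=K\cap k(X)$. This field is algebraically closed in $k(X)$, and $K^q\subset K_*\subset K$ for $q=p^{m_0}$. Uniruledness is unchanged by purely inseparable extensions. So $Z$ is not uniruled, by Proposition \ref{prop:nonuniruled}. To prove (1), we show that $X\dashrightarrow Z$ is the MRCC fibration.

Let $\widetilde X$ be the normalization of its graph. Since $X$ is smooth, the exceptional locus of $\widetilde X\to X$ has pure codimension one. By Abhyankar's lemma \cite[VI.1.2]{Kol96}, each component is covered by rational curves that are contracted in $X$. These curves are not contracted in $Z$. As $Z$ is not uniruled, no component dominates $Z$. Hence our map restricts to a proper morphism $X^0\to Z^0$, and the direct image of $\sO_{X^0}$ is $\sO_{Z^0}$.

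The variety $G_{\overline K}$ surjects onto the geometric generic fibre. By Proposition \ref{prop:fibre} and Lemma \ref{lem:RCC}, the fibres are rationally chain connected after shrinking $Z^0$. No rational curve passes through a very general point of $Z$. So a very general fibre contains every rational curve that meets it. This proves (1).

Assertions (2) and (3) are clear if $r=0$, so let $r>0$. Let $\phi$ be a splitting of $X$. The ring of global functions on the generic fibre of $X^0\to Z^0$ is $K_*$. So $\phi$ restricts to a nonzero map $\phi_*\colon K_*^{1/p}\to K_*$. The kernel of
\[
k(X)\otimes_{K_*}K_*^{1/p}\longrightarrow k(X)^{1/p}
\]
is an ideal on which $\mathrm{id}\otimes\phi_*$ vanishes. The pairing $(a,b)\mapsto\phi_*(ab)$ is nondegenerate, so this kernel is zero. This proves (3).

Let $K'_*$ be the separable closure of $K_*$ in $K'$. By Proposition \ref{prop:regular}, $K'_*/K_*$ is unramified at all divisorial valuations, and $\omega_*=\Tr_{K'/K'_*}(\omega)$ is regular at all of them. The form $\omega_*$ is nonzero, since a power of $\mathsf C$ factors through this trace and fixes $\omega$. The Galois group acts on $\omega$, and hence on $\omega_*$, through $\mathbb F_p^\times$. So $\omega_*^{\otimes(p-1)}$ descends to a nonzero element of $P_{p-1}(Z)$.

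Finally, $\phi_*$ corresponds to a rational section $\sigma$ of $\omega_Z^{\otimes(1-p)}$. The valuation of a prime divisor of $X$ restricts to a trivial or divisorial valuation $v$ of $K_*$. We have $\phi_*(\sO_v^{1/p})\subset\sO_v$, so $\sigma$ is regular at $v$. For $\theta\in P_m(Z)$, the rational function $\theta^{p-1}\sigma^m$ therefore has no poles on $X$, and it is constant. Hence any two nonzero elements of $P_m(Z)$ are proportional. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Here $K$ again denotes the function field of a curve over $k$.

For (1), we use \cite[Theorems 1.2 and 1.3]{JLR26}. They give a unique purely inseparable crepant cover of $V_{\overline K}$ whose smooth locus carries no nonzero section of any positive tensor power of $\Omega^1$, and they show that this cover has a positive curve. By uniqueness it is Galois invariant. It therefore descends to the perfect closure of $K$, and then to some $K^{1/p^e}$. This field is again the function field of a curve, so Theorem \ref{thm:B} applies. Under the additional hypothesis the cover is trivial, and we can take $e=0$.

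For (2), we may assume $k$ uncountable, since the existence of a section is insensitive to extension of the algebraically closed ground field. Apply Section \ref{sec:tower} to $X=V_{\overline K}$, with $H$ defined over $K$. The MRCC base is a point, so the proof of Theorem \ref{thm:A} gives $r=0$ and $G=Y$. By Proposition \ref{prop:fibre}, the purely inseparable cover $Y\to V_{\overline K}$ has a positive curve. It is built from Harder--Narasimhan filtrations, so it is Galois invariant, and we conclude as in (1).
\end{proof}

\begin{thebibliography}{GLP15}

\bibitem[AL03]{AL03}
I.~M. Aberbach and G.~J. Leuschke.
The $F$-signature and strong $F$-regularity.
\emph{Math. Res. Lett.}, 10:51--56, 2003.

\bibitem[Art62]{Art62}
M.~Artin.
Some numerical criteria for contractability of curves on algebraic surfaces.
\emph{Amer. J. Math.}, 84:485--496, 1962.

\bibitem[Art69]{Art69}
M.~Artin.
Algebraic approximation of structures over complete local rings.
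\emph{Publ. Math. IH\'ES}, 36:23--58, 1969.

\bibitem[Bar71]{Bar71}
C.~M. Barton.
Tensor products of ample vector bundles in characteristic $p$.
\emph{Amer. J. Math.}, 93:429--438, 1971.

\bibitem[BM16]{BM16}
F.~Bogomolov and M.~McQuillan.
Rational curves on foliated varieties.
In \emph{Foliation theory in algebraic geometry}, pages 21--51. Springer, 2016.

\bibitem[Bos01]{Bos01}
J.-B. Bost.
Algebraic leaves of algebraic foliations over number fields.
\emph{Publ. Math. IH\'ES}, 93:161--221, 2001.

\bibitem[CR22]{CR22}
J.~Carvajal-Rojas.
Finite torsors over strongly $F$-regular singularities.
\emph{\'Epijournal G\'eom. Alg\'ebrique}, 6, 2022.

\bibitem[dJS03]{dJS03}
A.~J. de Jong and J.~Starr.
Every rationally connected variety over the function field of a curve has a rational point.
\emph{Amer. J. Math.}, 125:567--580, 2003.

\bibitem[Eke87]{Eke87}
T.~Ekedahl.
Foliations and inseparable morphisms.
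In \emph{Algebraic geometry, Bowdoin 1985}, Proc. Sympos. Pure Math. 46, Part 2, pages 139--149. Amer. Math. Soc., 1987.

\bibitem[GHS03]{GHS03}
T.~Graber, J.~Harris, and J.~Starr.
Families of rationally connected varieties.
\emph{J. Amer. Math. Soc.}, 16:57--67, 2003.

\bibitem[GLP15]{GLP15}
Y.~Gongyo, Z.~Li, Zs.~Patakfalvi, K.~Schwede, H.~Tanaka, and R.~Zong.
On rational connectedness of globally $F$-regular threefolds.
\emph{Adv. Math.}, 280:47--78, 2015.

\bibitem[HH89]{HH89}
M.~Hochster and C.~Huneke.
Tight closure and strong $F$-regularity.
\emph{M\'em. Soc. Math. France}, 38:119--133, 1989.

\bibitem[JLR26]{JLR26}
E.~Jovinelly, B.~Lehmann, and E.~Riedl.
Globally $F$-regular varieties are rationally chain connected.
arXiv:2611.25068, 2026.

\bibitem[Kol96]{Kol96}
J.~Koll\'ar.
\emph{Rational curves on algebraic varieties}.
Springer, 1996.

\bibitem[Lan10]{Lan10}
A.~Langer.
A note on restriction theorems for semistable sheaves.
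\emph{Math. Res. Lett.}, 17:823--832, 2010.

\bibitem[MB89]{MB89}
L.~Moret-Bailly.
Groupes de Picard et probl\`emes de Skolem I.
\emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 22:161--179, 1989.

\bibitem[PZ21]{PZ21}
Zs.~Patakfalvi and M.~Zdanowicz.
Ordinary varieties with trivial canonical bundle are not uniruled.
\emph{Math. Ann.}, 380:1767--1799, 2021.

\bibitem[Tuc12]{Tuc12}
K.~Tucker.
$F$-signature exists.
\emph{Invent. Math.}, 190:743--765, 2012.

\bibitem[WW26]{WW26}
J.~Waldron and J.~Witaszek.
An irregular smooth Fano fourfold in positive characteristic.
arXiv:2609.29924, 2026.

\bibitem[Zha05]{Zha05}
Q.~Zhang.
On projective varieties with nef anticanonical divisors.
\emph{Math. Ann.}, 332:697--703, 2005.

\end{thebibliography}

\end{document}
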